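\documentclass[12pt,reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{cite}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\phi}{\varphi}

\begin{document}

\noindent{\huge A complete description of the spectra of multidimensional periodic Schr\"odinger operators}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\small\textbf{Abstract.} We determine which sets are spectra of Schr\"odinger operators with smooth periodic potentials in $\R^n$, $n\geq 2$. By theorems of Thomas and Parnovski, such a spectrum is a finite union of non-degenerate closed intervals, the last of which is a half-line. We prove the converse: every set of this form is exactly the whole spectrum of such an operator. The potential can be a trigonometric polynomial. The lattice of periods can also be prescribed: any lattice is allowed for $n=2,3$, and any rectangular or rational lattice for $n\geq 4$. As an application we construct $3D$ photonic crystals whose Maxwell operator has an arbitrary preassigned finite system of gaps and no other gaps.}

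\section*{Introduction}

The spectrum of a periodic self-adjoint elliptic operator is a locally finite union of \textit{bands}, which may be separated by \textit{gaps} (see \cite{Kuchment,Reed}). Waves with frequencies in a gap do not propagate. For this reason one would like to design periodic media with given gaps, and to know which systems of bands and gaps are possible at all.

For the Schr\"odinger operator $-\Delta+V$ on the line, the answer was found by Marchenko and Ostrovskii \cite{MO}. It is a rigid one: the edges of the gaps must satisfy arithmetic conditions. For a smooth periodic potential in $\R^n$, $n\geq 2$, two restrictions are known. No band degenerates to a point (Thomas \cite{Thomas}), and the number of gaps is finite. The second statement is the Bethe--Sommerfeld conjecture, proved in all dimensions by Parnovski \cite{Parnovski} after earlier work that includes \cite{DT,Skriganov}.

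In the present work we show that there are no further restrictions (Theorem \ref{th1}). Given any numbers $\mu_0<\sigma_1<\mu_1<\dots<\sigma_m<\mu_m$, we construct a periodic potential whose spectrum is exactly
$$[\mu_0,\sigma_1]\cup[\mu_1,\sigma_2]\cup\dots\cup[\mu_m,\infty).$$
As a consequence we describe all spectra of periodic weighted Laplacians (Corollary \ref{cor}), and we prescribe the whole spectrum of a three-dimensional Maxwell operator (Theorem \ref{th2}).

The potential consists of finitely many layers of small traps in each period cell. Every layer produces one short band, whose position we control, and these bands are made to overlap. The main difficulty is to exclude additional gaps. The Bethe--Sommerfeld theorem gives a threshold above which there are none, but the threshold depends on the potential, and it moves when traps are added to fill the gaps below it. We avoid this circle in two ways. If the lattice splits orthogonally, we separate variables, so that all high energies are covered by one factor which is fixed in advance. For a general lattice in $\R^2$ or $\R^3$, we confine the traps to a thin slab and obtain a threshold that does not depend on the slab.

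Our starting point is the paper of Khrabustovskyi and Khruslov \cite{KK}. They showed that periodically distributed trap-like screens open a gap in the spectrum of the Neumann Laplacian, and that this gap converges to a preassigned interval as the period tends to zero. Several gaps were controlled in the same sense for Neumann Laplacians \cite{Khrab14,KK22}, for periodic manifolds \cite{Khrab12} and for Schr\"odinger operators with singular interactions \cite{EK}. These results are asymptotic and concern a bounded part of the spectrum. Exact control of the first gaps is known for quantum graphs \cite{Khrab20}. We know of no earlier description of the possible spectra for regular periodic potentials in dimension $n\geq 2$. For classical wave equations with general coefficients the number of gaps can be infinite \cite{AGQ}.

Several of our tools are borrowed. Small traps and Dirichlet--Neumann bracketing are used as in \cite{KK}. The passage from approximate to exact eigenvalues by a topological argument goes back to \cite{CdV,HKP}. Separation of variables is a classical source of examples, see \cite{FK,DFG}. The Fourier coefficients of the counting function were applied to the Bethe--Sommerfeld problem in \cite{DT}.

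Section \ref{sec1} contains the definitions and the main result, which is proved in Section \ref{sec2}. Section \ref{sec3} is devoted to photonic crystals.

\section{\label{sec1}Setting of the problem and the main result}

All potentials below are real and bounded. For a potential $V$ in $\R^n$ we denote by $\A_V=-\Delta+V$ the self-adjoint operator in $L_2(\R^n)$ with domain $H^2(\R^n)$, and by $\sigma(\A_V)$ its spectrum.

Let $\Gamma\subset\R^n$ be a lattice of full rank, and let $\Gamma^*=\{\xi:\ \xi\cdot\gamma\in2\pi\Z\ \ \forall\gamma\in\Gamma\}$. A \textit{$\Gamma$-periodic trigonometric polynomial} is a finite linear combination of the functions $e^{i\xi\cdot x}$, $\xi\in\Gamma^*$.

We call $\Gamma$ \textit{split} if it contains a non-zero vector whose orthogonal complement is spanned by vectors of $\Gamma$. Rectangular lattices are split. So are the rational lattices, that is, those whose Gram matrix is proportional to a rational matrix.

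A \textit{finite-gap set} is a set of the form
\begin{gather}\label{Sigma}
\Sigma=[\mu_0,\infty)\setminus\bigcup_{j=1}^m(\sigma_j,\mu_j),\qquad
\mu_0<\sigma_1<\mu_1<\dots<\sigma_m<\mu_m,\quad m\geq 0.
\end{gather}

\begin{theorem}\label{th1}
Let $n\geq 2$ and let $\Gamma\subset\R^n$ be a lattice. If $n\geq 4$, suppose that $\Gamma$ is split. Then the following properties of a set $\Sigma\subset\R$ are equivalent:
\begin{itemize}
\item[(i)] $\Sigma=\sigma(\A_V)$ for some $\Gamma$-periodic $V\in C^\infty(\R^n)$;
\item[(ii)] $\Sigma=\sigma(\A_V)$ for some $\Gamma$-periodic trigonometric polynomial $V$;
\item[(iii)] $\Sigma$ is a finite-gap set.
\end{itemize}
The implication \textup{(i)}$\Rightarrow$\textup{(iii)} holds for every lattice. Hence, in every dimension $n\geq2$, the spectra of Schr\"odinger operators with smooth periodic potentials are precisely the finite-gap sets.
\end{theorem}

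For a smooth periodic function $a>0$, let $\mathcal{B}_a=-a^{-1}\div(a\nabla)$ be the weighted Laplacian in $L_2(\R^n,a\,dx)$.

\begin{corollary}\label{cor}
Let $n$ and $\Gamma$ be as in Theorem \ref{th1}. The spectra of the operators $\mathcal{B}_a$ with smooth $\Gamma$-periodic $a>0$ are precisely the finite-gap sets with $\mu_0=0$. Each of them is attained with a real-analytic $a$.
\end{corollary}

\begin{proof}
Multiplication by $\phi=\sqrt a$ transforms $\mathcal{B}_a$ unitarily into $\A_V$ with $V=\Delta\phi/\phi$, and $\min\sigma(\mathcal{B}_a)=0$. This gives one direction. Conversely, let $\mu_0=0$ and take $V$ from (ii). The equation $-\Delta\phi+V\phi=0$ has a positive periodic solution, which is real-analytic. Set $a=\phi^2$.
\end{proof}

\begin{remark}
The theorem fails for $n=1$. There the quasimomentum is determined by the spectrum, and its increment over each bounded component must be an integer multiple of $\pi$ divided by the period \cite{MO}.
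\end{remark}

\begin{remark}
For non-split lattices in dimension $n\geq4$ we do not prove (iii)$\Rightarrow$(i). The proof gives only the following in that case: for every finite-gap set $\Sigma$ and every $E$ there is a $\Gamma$-periodic trigonometric polynomial $V$ such that $\sigma(\A_V)$ and $\Sigma$ coincide in $(-\infty,E]$.
\end{remark}

\begin{remark}
Take $a$ from Corollary \ref{cor} and equip $\R^n\times(\R/2\pi\Z)$ with the metric $dx^2+\delta^2a(x)^2ds^2$. On the $k$-th Fourier mode in $s$, the Laplace--Beltrami operator acts as $\mathcal{B}_a+k^2(\delta a)^{-2}$. For small $\delta$ the modes $k\neq0$ contribute only to $[\mu_m,\infty)$. Thus every finite-gap set with $\mu_0=0$ is the whole spectrum of a real-analytic periodic manifold. This is an exact form of the asymptotic result of \cite{Khrab12} in dimensions $\geq 3$.
\end{remark}

\section{\label{sec2}Proof of Theorem \ref{th1}}

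Throughout this section $\eps$ is a small parameter with $\eps^{-1}\in\mathbb{N}$. The letters $C$, $c$ stand for positive constants that do not depend on $\eps$. We write $x=(x_1,x')\in\R\times\R^{n-1}$.

\subsection{\label{ss21}Preliminaries}

Let $W$ be a potential in $\R^\nu$, $\nu\geq1$, which is periodic with respect to a lattice $\Lambda$. For $\theta\in\R^\nu$ we denote by $\lambda_1(\theta)\leq\lambda_2(\theta)\leq\dots$ the \textit{Bloch eigenvalues}. These are the eigenvalues of $-\Delta+W$ on a period cell under the conditions $u(x+\gamma)=e^{i\theta\cdot\gamma}u(x)$, $\gamma\in\Lambda$. We use the following known facts (see \cite{Kuchment,Reed} for the first three).
\begin{itemize}
\item[(F1)] The functions $\lambda_k$ are continuous and $\Lambda^*$-periodic, and they tend to $\infty$ uniformly as $k\to\infty$. Their ranges are the bands, whose union is $\sigma(\A_W)$.
\item[(F2)] They increase with $W$, and they change by at most $\|W-\widetilde W\|_\infty$ if $W$ is replaced by $\widetilde W$.
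\item[(F3)] If $W$ is smooth, then no $\lambda_k$ is constant \cite{Thomas}, and the bottom of the spectrum corresponds to a positive periodic eigenfunction.
\item[(F4)] If $W$ is smooth and $\nu\geq2$, then $\sigma(\A_W)$ contains a half-line \cite{Parnovski}.
\end{itemize}
We also use the scaling relation
\begin{gather}\label{scale}
\sigma(\A_V)=\eps^{-2}\sigma(\A_W)\quad\text{for}\quad V(x)=\eps^{-2}W(x/\eps).
\end{gather}
Finally, let a continuous periodic potential depend affinely on a parameter in a cube. Then its Fej\'er means are real trigonometric polynomials which depend affinely on the parameter and converge uniformly in $x$ and in the parameter.

The implication (ii)$\Rightarrow$(i) is trivial, and (i)$\Rightarrow$(iii) follows from (F1), (F3) and (F4). It remains to prove (iii)$\Rightarrow$(ii). We fix a set $\Sigma$ of the form \eqref{Sigma}. For $m=0$ one can take $V=\mu_0$, so let $m\geq1$. Put
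$$w_*=\min_{1\leq j\leq m}(\sigma_j-\mu_{j-1}).$$

Let $w\in(0,w_*)$ and $R\geq0$ be given. Divide each of the intervals
$$[\mu_0,\sigma_1-w],\ \dots,\ [\mu_{m-1},\sigma_m-w],\quad[\mu_m,\mu_m+R]$$
into pieces of length at most $w/2$. Let $c_1<\dots<c_J$ be all the division points, including the endpoints, and let $J_0$ be the number of those below $\mu_m$. If $R=0$, then $J=J_0+1$ and $c_J=\mu_m$. We set
$$\eta=\frac14\min_{k,j}\{c_{k+1}-c_k,\ \mu_j-\sigma_j\},\qquad Q=[-\eta,\eta]^J.$$
Note that $\eta\leq w/8$, and that the numbers $c_k+t_k$ increase with $k$ for every $t\in Q$. The next lemma turns approximate band edges into exact ones.

\begin{lemma}\label{lm1}
Let $\alpha_1,\dots,\alpha_J$ and $\beta_1,\dots,\beta_{J_0}$ be continuous functions on $Q$ such that
\begin{gather}\label{ab}
|\alpha_k(t)-c_k-t_k|\leq\eta,\qquad|\beta_k(t)-c_k-w-t_k|\leq\eta .
\end{gather}
Then there is $t\in Q$ for which
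\begin{gather}\label{exact}
\bigcup_{k\leq J_0}[\alpha_k(t),\beta_k(t)]=\Sigma\cap(-\infty,\mu_m),\qquad\alpha_k(t)=c_k\ \text{ for }k>J_0.
\end{gather}
\end{lemma}

\begin{proof}
Put $f_k=\beta_k-c_k-w$ if $c_k$ is one of the points $\sigma_j-w$, and $f_k=\alpha_k-c_k$ otherwise. By \eqref{ab}, the map $t\mapsto t-f(t)$ sends $Q$ into itself. By Brouwer's theorem, $f(t)=0$ for some $t\in Q$. This gives the second equality in \eqref{exact}.

Now consider the indices $k$ with $c_k\in[\mu_{j-1},\sigma_j-w]$. For the first of them $\alpha_k=\mu_{j-1}$, and for the last one $\beta_k=\sigma_j$. We have $|\alpha_k-c_k|\leq2\eta$ and $|\beta_k-c_k-w|\leq2\eta$, while the points $c_k$ are at least $4\eta$ apart. So all these intervals $[\alpha_k,\beta_k]$ lie in $[\mu_{j-1},\sigma_j]$. Neighbouring intervals intersect, because
$$\alpha_{k+1}\leq c_k+w/2+2\eta\leq c_k+w-2\eta\leq\beta_k.$$
Hence their union is $[\mu_{j-1},\sigma_j]$.
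\end{proof}

\subsection{\label{ss22}Asymptotic behaviour of the eigenvalues of a trap}

Let $\nu\geq1$ and $r>0$. Fix $\psi\in C^\infty(\R^\nu)$ such that $0\leq\psi\leq1$, $\psi(y)=0$ exactly when $|y|\leq r$, and $\psi(y)=1$ for $|y|\geq2r$. We denote by $\lambda_k^N(\tau)$ and $\lambda_k^D(\tau)$ the Neumann and Dirichlet eigenvalues of $-\Delta+\tau^2\psi$ in the ball $B=\{|y|<4r\}$.

\begin{lemma}\label{lm2}
There are $\kappa,C,\tau_0>0$ such that for $\tau\geq\tau_0$
$$0\leq\lambda_1^N\leq\lambda_1^D\leq C,\qquad\lambda_1^D-\lambda_1^N\leq Ce^{-r\tau},\qquad\lambda_2^N\geq\lambda_1^D+\kappa.$$
\end{lemma}

\begin{proof}
Let $E_1<E_2$ be the first two Dirichlet eigenvalues of $-\Delta$ in $B_r=\{|y|<r\}$. By the min-max principle, $\lambda_k^N\leq\lambda_k^D\leq E_k$. Thus the first two orthonormal Neumann eigenfunctions are bounded in $H^1(B)$. Along subsequences $\tau\to\infty$ they converge weakly in $H^1(B)$ and strongly in $L_2(B)$. The limits are orthonormal and vanish where $\psi>0$, so they belong to $H^1_0(B_r)$. It follows that $\liminf\lambda_2^N\geq E_2$, and we can take $\kappa=(E_2-E_1)/2$.

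The remaining estimate follows by Agmon's method \cite{Agmon}. Let $u$ be the real normalized eigenfunction for $\lambda_1^N$. For every real Lipschitz function $g$,
\begin{gather}\label{agmon}
\int_B\Big(|\nabla(gu)|^2+(\tau^2\psi-\lambda_1^N)g^2u^2\Big)dy=\int_B|\nabla g|^2u^2dy.
\end{gather}
Take $g=\exp\big(\frac\tau2\min\{(|y|-2r)_+,r\}\big)$. Then $g=1$ for $|y|\leq2r$ and $|\nabla g|\leq\tau g/2$, so
$$\Big(\frac34\tau^2-E_1\Big)\int_{B\cap\{|y|>2r\}}g^2u^2dy\leq E_1.$$
Hence $\int_{B\cap\{|y|>3r\}}u^2dy\leq e^{-r\tau}$ for large $\tau$. Next take in \eqref{agmon} a fixed $g\in C_0^\infty(B)$ equal to $1$ for $|y|\leq3r$. The Rayleigh quotient of $gu\in H_0^1(B)$ is then at most $\lambda_1^N+Ce^{-r\tau}$.
\end{proof}

We build two potentials from these traps. The first one will depend on $x'$. It has an isolated lowest band of prescribed length.

\begin{lemma}\label{lm3}
Let $\Gamma'$ be a lattice in $\R^\nu$. There are $\kappa,C>0$ such that for every small $\delta>0$ there is a smooth $\Gamma'$-periodic potential $p$ with $\|p\|_\infty\leq C\ln^2\delta$ whose first two Bloch eigenvalues $e_1$, $e_2$ satisfy
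$$\min e_1=0,\qquad\max e_1=\delta,\qquad e_2\geq\kappa.$$
\end{lemma}

\begin{proof}
Choose $r$ so that the balls $\overline B+\gamma$, $\gamma\in\Gamma'$, are disjoint. Let $p_\tau(y)=\tau^2\psi(y-\gamma)$ on $B+\gamma$, and $p_\tau=\tau^2$ elsewhere. Increase $\tau_0$ so that $\tau_0^2\geq E_1+\kappa$. Dirichlet--Neumann bracketing along $\partial B$ shows that for $\tau\geq\tau_0$ the Bloch eigenvalues of $p_\tau$ satisfy
$$\lambda_1^N\leq e_1\leq\lambda_1^D,\qquad e_2\geq\lambda_1^D+\kappa.$$
The length $\delta(\tau)$ of the first band is continuous by (F2), positive by (F3), and at most $Ce^{-r\tau}$. Hence every $\delta<\delta(\tau_0)$ equals $\delta(\tau)$ for some $\tau\in[\tau_0,r^{-1}\ln(C/\delta)]$. For this $\tau$ put $p=p_\tau-\min e_1$.
\end{proof}

The second potential will depend on $x_1$. It is a row of $K\leq J$ traps tuned to the energies $\eps^2(c_k+t_k)$. From now on we use Lemma \ref{lm2} with $\nu=1$, $r=1$ and
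$$\tau=\ln^2\eps,$$
so that $e^{-\tau}=o(\eps^2)$. We denote by $\kappa\leq1$ a constant suitable for both Lemma \ref{lm2} and Lemma \ref{lm3}.

Let $I_k=(10k-4,10k+4)$, $k=1,\dots,K$. Put $\Psi(y)=\psi(y-10k)$ on $I_k$, and $\Psi=1$ elsewhere. Fix a continuous function $\zeta$ with $0\leq\zeta\leq1$, equal to $1$ on $[-4,4]$ and to $0$ outside $(-5,5)$. For $t\in Q$ we define
\begin{gather}\label{q}
q_t(y)=\tau^2\Psi(y)-\lambda_1^D(\tau)+\eps^2\sum_{k=1}^K(c_k+t_k)\zeta(y-10k).
\end{gather}
This function is continuous in $y$, affine in $t$, and equal to one and the same constant on both sides of $(5,10K+5)$. By Lemma \ref{lm2}, the following holds as $\eps\to0$, uniformly in $t\in Q$.
\begin{itemize}
\item[(Q1)] $|q_t|\leq C\tau^2$ everywhere, and $q_t\geq\tau^2-C$ outside $I_1\cup\dots\cup I_K$.
\item[(Q2)] The first Dirichlet and the first Neumann eigenvalue of $-d^2/dy^2+q_t$ on $I_k$ are both $\eps^2(c_k+t_k+o(1))$. The second Neumann eigenvalue is at least $\kappa/2$.
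\end{itemize}

\subsection{\label{ss23}The case of a split lattice}

Here we look for a potential $V(x)=q(x_1)+p(x')$, for which
\begin{gather}\label{sum}
\sigma(\A_V)=\sigma(\A_q)+\sigma(\A_p).
\end{gather}
We choose $p$ first. It has to satisfy only one condition.

\begin{lemma}\label{lm4}
Let $p$ be a smooth periodic potential in $\R^{n-1}$ such that
\begin{gather}\label{P}
\sigma(\A_p)\cap(-\infty,\mu_m-\mu_0]=[0,w]\quad\text{with}\quad0<w<w_*.
\end{gather}
Then for every $L>0$ there is an $L$-periodic trigonometric polynomial $q$ on $\R$ with $\sigma(\A_q)+\sigma(\A_p)=\Sigma$.
\end{lemma}

\begin{proof}
We claim that there is $R>0$ with the following property:
\begin{gather}\label{R}
\text{for every }\lambda\geq0\text{ the set }\sigma(\A_p)\cap[\lambda,\lambda+R]\text{ contains a closed interval of length }w.
\end{gather}
For $n\geq3$ this follows from (F4). For $n=2$, let $b$ be the period of $p$. By (F2), $\sigma(\A_p)$ contains every positive number whose distance from the points $(\pi k/b)^2$, $k\in\Z$, exceeds $\|p\|_\infty$. The spacing of these points tends to infinity, which gives \eqref{R}.

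With these $w$ and $R$ we define $c_k$, $\eta$, $Q$ as in Subsection \ref{ss21}, and $q_t$ by \eqref{q} with $K=J$. Restrict $q_t$ to $[0,L/\eps]$ and extend it periodically. The result is continuous for small $\eps$. By bracketing at the ends of the intervals $I_k$ and by (Q1), (Q2), its Bloch eigenvalues satisfy
$$\lambda_k(\theta)=\eps^2(c_k+t_k+o(1))\quad(k\leq J),\qquad\lambda_{J+1}(\theta)\geq\kappa/2,$$
uniformly in $\theta$ and $t$. Fix a small $\eps$, rescale as in \eqref{scale} and pass to a close Fej\'er mean. We obtain a continuous family of $L$-periodic trigonometric polynomials $\widetilde q_t$. Their bands $B_k(t)$ lie within distance $\eta$ of $c_k+t_k$ for $k\leq J$, and in $[\mu_m,\infty)$ for $k>J$.

Apply Lemma \ref{lm1} to $\alpha_k=\min B_k$ and $\beta_k=\max B_k+w$, and let $q=\widetilde q_t$ for the resulting $t$. Then
\begin{gather}\label{split}
\bigcup_{k\leq J_0}\big(B_k+[0,w]\big)=\Sigma\cap(-\infty,\mu_m),\qquad\min B_k=c_k\quad(J_0<k\leq J).
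\end{gather}
In particular, $\min\sigma(\A_q)=\mu_0$. The bands $B_k$ with $k>J_0$ lie in $[\mu_m,\infty)$, and $\sigma(\A_p)\setminus[0,w]$ lies above $\mu_m-\mu_0$. Hence $\sigma(\A_q)+\sigma(\A_p)$ coincides with $\Sigma$ below $\mu_m$.

It remains to cover $[\mu_m,\infty)$. If $\lambda\in[\mu_m,\mu_m+R]$, then $\lambda\in c_k+[0,w]$ for some $k>J_0$, and $c_k\in\sigma(\A_q)$ by \eqref{split}. If $\lambda>\mu_m+R$, then \eqref{R} gives a closed interval
$$I\subset\sigma(\A_p)\cap[\lambda-\mu_m-R,\lambda-\mu_m]$$
of length $w$. The interval $\lambda-I$ lies in $[\mu_m,\mu_m+R]$, so it contains some $c_k$ with $k>J_0$. Therefore $\lambda\in c_k+I\subset\sigma(\A_q)+\sigma(\A_p)$.
\end{proof}

Condition \eqref{P} can be met by a trigonometric polynomial for any lattice $\Gamma'\subset\R^{n-1}$. Indeed, take the potential of Lemma \ref{lm3} with $\delta=\eps^2w_*/2$ and rescale it as in \eqref{scale}. The new potential is $\Gamma'$-periodic because $\eps^{-1}\in\mathbb{N}$. Its first band is $[0,w_*/2]$, and the rest of its spectrum lies above $\kappa\eps^{-2}$. Now fix a small $\eps$, take a close Fej\'er mean, and add a constant so that the spectrum starts at $0$.

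Let $\Gamma$ be split, and direct the $x_1$-axis along the vector $\gamma$ from the definition. The sublattice $\Z\gamma\oplus(\Gamma\cap\gamma^\perp)$ has finite index in $\Gamma$. Dividing it by the index, we get $\Gamma\subset L\Z\oplus\Gamma'$ for some $L>0$ and some lattice $\Gamma'\subset\R^{n-1}$. By Lemma \ref{lm4} and \eqref{sum}, the $\Gamma$-periodic trigonometric polynomial $V=q(x_1)+p(x')$ has spectrum $\Sigma$. This proves Theorem \ref{th1} for split lattices in all dimensions.

\subsection{\label{ss24}Absence of gaps at high energies}

For a general lattice the variables do not separate, and we need another way to exclude high gaps. It is essential that the constant $\delta_0$ in the next lemma does not depend on $\gamma$.

\begin{lemma}\label{lm5}
Let $n\in\{2,3\}$, let $\Gamma'$ be a lattice in the hyperplane $x_1=0$, and let $\rho_0>0$. There is $\delta_0=\delta_0(\Gamma',\rho_0)>0$ with the following property. Let $\gamma$ be a vector with first coordinate $\ell>0$, and let $U$ be periodic with respect to $\Lambda=\Z\gamma\oplus\Gamma'$. Suppose that $|U(x)|\leq g(x_1)$, where $g$ is a bounded $\ell$-periodic function whose mean value $\bar g>0$ satisfies
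\begin{gather}\label{small}
\sqrt{\bar g}\,(1+\|g\|_\infty)\leq\delta_0.
\end{gather}
Then $[\rho_0^2,\infty)\subset\sigma(\A_U)$.
\end{lemma}

\begin{proof}
Suppose that $\rho\geq\rho_0$ and $\rho^2\notin\sigma(\A_U)$. For a $\Lambda$-periodic potential $W$, let $N_W(\theta)$ be the number of its Bloch eigenvalues below $\rho^2$. We write
$$\langle f\rangle=(2\pi)^{-n}\int_{\R^n/\Lambda^*}f(\theta)\,d\theta.$$
By (F1), $N_U$ is constant. By (F2), both $N_U$ and $N_0$ lie between $N_g$ and $N_{-g}$. Hence for every $\gamma'\in\Gamma'\setminus\{0\}$
\begin{gather}\label{compare}
\big|\langle N_0\,e^{i\theta\cdot\gamma'}\rangle\big|=\big|\langle(N_0-N_U)\,e^{i\theta\cdot\gamma'}\rangle\big|\leq\langle N_{-g}\rangle-\langle N_g\rangle.
\end{gather}

We first bound the left-hand side from below. Since $N_0(\theta)$ is the number of points of $\theta+\Lambda^*$ in the ball of radius $\rho$,
$$\langle N_0\,e^{i\theta\cdot\gamma'}\rangle=(2\pi)^{-n}\int_{|\xi|<\rho}e^{i\xi\cdot\gamma'}d\xi=\Big(\frac{\rho}{2\pi|\gamma'|}\Big)^{n/2}J_{n/2}(\rho|\gamma'|).$$
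The Bessel function satisfies $J_{n/2}(y)=\sqrt{2/(\pi y)}\,\big(\cos(y-\phi)+O(1/y)\big)$ with $\phi=(n+1)\pi/4$. If $\cos(y-\phi)=0$, then $\cos(2y-\phi)=-\cos\phi\neq0$. By periodicity and continuity,
$$\max\{|\cos(y-\phi)|,\,|\cos(2y-\phi)|\}\geq c>0\quad\text{for all }y.$$
Fix $\gamma_0\in\Gamma'$ with $\rho_0|\gamma_0|$ large enough. Then for $\gamma'=\gamma_0$ or for $\gamma'=2\gamma_0$ we get
\begin{gather}\label{lower}
\big|\langle N_0\,e^{i\theta\cdot\gamma'}\rangle\big|\geq c_0\rho^{(n-1)/2},\qquad c_0=c_0(\Gamma',\rho_0)>0.
\end{gather}

Now we bound the right-hand side of \eqref{compare}. Let $k_\pm(E)$ be the integrated density of states of $-d^2/dx_1^2\pm g$ on the line. Separation of variables gives
$$\langle N_{\pm g}\rangle=(2\pi)^{1-n}\int_{\R^{n-1}}k_\pm(\rho^2-|\xi'|^2)\,d\xi'.$$
For $E>0$, the Pr\"ufer angle of a solution of $-u''\pm gu=Eu$ obeys $\vartheta'=\sqrt E\mp gE^{-1/2}\sin^2\vartheta$. By the oscillation theorem, $\pi k_\pm(E)$ is the mean growth rate of $\vartheta$. Therefore
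$$\big|k_\pm(E)-\sqrt E/\pi\big|\leq\frac{\bar g}{\pi\sqrt E}\qquad(E>0).$$
For $E\leq0$ we have $k_+(E)=0$ and $k_-(E)\leq k_-(\bar g)\leq2\sqrt{\bar g}/\pi$. Also $k_-(E)=0$ for $E<-\|g\|_\infty$. Since $n\leq3$, the set $\{\xi':\ \rho^2\leq|\xi'|^2\leq\rho^2+\|g\|_\infty\}$ has measure at most $\pi(1+\|g\|_\infty)$. Thus
$$\langle N_{-g}\rangle-\langle N_g\rangle\leq C\bar g\int_{|\xi'|<\rho}\frac{d\xi'}{\sqrt{\rho^2-|\xi'|^2}}+C\sqrt{\bar g}\,(1+\|g\|_\infty)\leq C\delta_0(\rho^{n-2}+1)$$
with absolute constants $C$. Here we used $\bar g\leq\sqrt{\bar g}\,\|g\|_\infty^{1/2}\leq\delta_0$. Finally, $0\leq n-2\leq(n-1)/2$, so the last bound is at most $C_1(\rho_0)\,\delta_0\,\rho^{(n-1)/2}$. For $\delta_0<c_0/C_1$ this contradicts \eqref{compare} and \eqref{lower}.
\end{proof}

\subsection{\label{ss25}Asymptotic behaviour of the lowest bands}

In this subsection $n\geq2$ and $\Gamma$ are arbitrary. Let $\gamma_1,\dots,\gamma_n$ be a basis of $\Gamma$. We choose coordinates so that $\gamma_2,\dots,\gamma_n$ generate a lattice $\Gamma'$ in the hyperplane $x_1=0$, and $\gamma_1$ has first coordinate $L>0$. Put
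$$\Gamma^\eps=\Z\,\eps^{-1}\gamma_1\oplus\Gamma',\qquad\ell=L/\eps.$$
Then $\Gamma\subset\eps\Gamma^\eps$.

We define $c_k$, $\eta$, $Q$ with $w=w_*/2$ and $R=0$, so that $J=J_0+1$. Let $q_t$ be given by \eqref{q} with $K=J_0$, and let $p$ be the potential of Lemma \ref{lm3} with $\delta=w\eps^2$. Then $\|p\|_\infty\leq C\tau$. By (Q1), for small $\eps$,
\begin{gather}\label{barrier}
q_t(x_1)+p(x')\geq1\quad\text{if }x_1\notin I_1\cup\dots\cup I_K.
\end{gather}

Let $X=10K+10$. Fix a continuous function $\chi$ with $0\leq\chi\leq1$, equal to $1$ on $[1,X-1]$ and to $0$ outside $(0,X)$. For $0\leq x_1\leq\ell$ we set
\begin{gather}\label{U}
U_t(x)=\chi(x_1)\big(q_t(x_1)+p(x')\big)+(1-\chi(x_1))\,\eps^2M,\qquad M=\mu_m+t_J-\frac{\pi^2}{L^2}.
\end{gather}
This function is $\Gamma'$-periodic and equals $\eps^2M$ for $x_1=0$ and for $x_1=\ell$. So it extends to a continuous $\Gamma^\eps$-periodic potential, which is affine in $t$. The traps occupy a slab of fixed width $X$, and the potential is constant in the rest of the long cell.

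For $\theta=(\theta_1,\theta')$ we denote by $d(\theta')$ the distance from $\theta'$ to the lattice dual to $\Gamma'$. Recall that $e_1(\theta')$ is the first Bloch eigenvalue of $p$. Its range is $[0,w\eps^2]$.

\begin{lemma}\label{lm6}
As $\eps\to0$, the Bloch eigenvalues of $U_t$ satisfy, uniformly in $\theta$ and $t\in Q$,
\begin{align}
\lambda_k(\theta)&=\eps^2(c_k+t_k+o(1))+e_1(\theta'),\qquad k\leq J_0,\label{b1}\\
\lambda_J(\theta)&\geq\min\big\{\eps^2(\mu_m+t_J+o(1))+d(\theta')^2,\ \kappa/2\big\},\label{b2}\\
\lambda_J(0)&\leq\eps^2(\mu_m+t_J+o(1)).\label{b3}
\end{align}
\end{lemma}

\begin{proof}
We use bracketing along hyperplanes $x_1=\mathrm{const}$ in the slab $2<x_1<\ell+2$. On each piece we keep the $\theta'$-periodic conditions in $x'$.

On the piece $x_1\in I_k$ the variables separate. By (Q2) and Lemma \ref{lm3}, its first eigenvalue equals the right-hand side of \eqref{b1}, for both Dirichlet and Neumann conditions. Its second eigenvalue is at least $\kappa/2$. These $J_0$ first eigenvalues increase with $k$ and do not exceed $\eps^2(\sigma_m+\eta+o(1))$. Note that $\sigma_m+\eta<\mu_m-\eta\leq\mu_m+t_J$.

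For the upper bounds we impose Dirichlet conditions on these pieces and on the piece $X<x_1<\ell$. The first eigenvalue of the latter is
$$\eps^2M+\pi^2(\ell-X)^{-2}+d(\theta')^2=\eps^2(\mu_m+t_J+o(1))+d(\theta')^2.$$
This gives the upper bound in \eqref{b1}, as well as \eqref{b3}.

For the lower bounds we impose Neumann conditions at the ends of the intervals $I_k$ and at $x_1=2$, $X-2$, $\ell+2$. On the pieces with $x_1\in(2,X-2)\setminus\bigcup_kI_k$ we have $U_t\geq1$ by \eqref{barrier}.

There remains the piece $x_1\in G=(X-2,\ell+2)$. Let $G_0$ be the union of the two unit intervals at the ends of $G$. Then $G_1=G\setminus G_0$ is an interval of length $\ell_1=\ell-X+2$. By \eqref{barrier} and \eqref{U}, for small $\eps$ we have $U_t\geq\eps^2M$ over $G_1$ and $U_t\geq\eps^2M+\frac12$ over $G_0$. We claim that for $v\in H^1(G)$
\begin{gather}\label{robin}
\int_G|v'|^2+\frac12\int_{G_0}|v|^2\geq\frac{\pi^2}{(\ell_1+10)^2}\int_G|v|^2.
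\end{gather}
Indeed, the minimum of $\int_0^1(|v'|^2+\frac14|v|^2)$ with $v(1)$ fixed is $\frac12\tanh\frac12\cdot|v(1)|^2\geq\frac15|v(1)|^2$. So the left-hand side of \eqref{robin} is at least
$$\int_{G_1}|v'|^2+\frac15\sum_{y\in\partial G_1}|v(y)|^2+\frac14\int_{G_0}|v|^2.$$
The first two terms form the Dirichlet integral of the function obtained by continuing $v|_{G_1}$ linearly to zero over a length $5$ on each side. Their sum is therefore at least $\pi^2(\ell_1+10)^{-2}\int_{G_1}|v|^2$. This proves \eqref{robin} for small $\eps$.

By \eqref{robin}, the spectrum of the last piece is bounded below by
$$\eps^2M+\pi^2(\ell_1+10)^{-2}+d(\theta')^2=\eps^2(\mu_m+t_J+o(1))+d(\theta')^2.$$
Collecting the pieces, we get the lower bound in \eqref{b1} and the estimate \eqref{b2}.
\end{proof}

\subsection{End of the proof of Theorem \ref{th1}}

Let $\widetilde U_t$ be a Fej\'er mean of $U_t$ on $\R^n/\Gamma^\eps$ with $\|\widetilde U_t-U_t\|_\infty\leq\eps^3$ for all $t\in Q$. Then
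$$V_t(x)=\eps^{-2}\widetilde U_t(x/\eps)$$
is a $\Gamma$-periodic trigonometric polynomial. Let $[\alpha_k(t),\beta_k(t)]$ be its $k$-th band, numbered with respect to the lattice $\eps\Gamma^\eps$. The endpoints are continuous in $t$ by (F2).

By Lemma \ref{lm6}, (F2) and \eqref{scale}, the inequalities \eqref{ab} hold for small $\eps$. Fix $\theta'_*$ with $d(\theta'_*)>0$ and put $\rho_0^2=\frac12\min\{d(\theta'_*)^2,\kappa/2\}$. By \eqref{b2}, we also have $\beta_J(t)\geq\rho_0^2\eps^{-2}$ for small $\eps$.

Choose $t$ according to Lemma \ref{lm1}. Then the first $J_0$ bands fill $\Sigma\cap(-\infty,\mu_m)$. The $J$-th band starts at $\mu_m$ and contains $[\mu_m,\rho_0^2\eps^{-2}]$, and all later bands lie in $[\mu_m,\infty)$. Thus
\begin{gather}\label{low}
\sigma(\A_{V_t})\cap(-\infty,\rho_0^2\eps^{-2}]=\Sigma\cap(-\infty,\rho_0^2\eps^{-2}].
\end{gather}
So far $n$ and $\Gamma$ were arbitrary, which justifies the second remark of Section \ref{sec1}.

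Now let $n\in\{2,3\}$. By (Q1) and \eqref{U}, we have $|\widetilde U_t(x)|\leq g(x_1)$, where $g$ is the $\ell$-periodic function equal to $C\tau^2$ on $[0,X]$ and to $C\eps^2$ on $(X,\ell)$. Since $\tau=\ln^2\eps$ and $\ell=L/\eps$,
$$\bar g\leq C\eps\ln^4\eps,\qquad\|g\|_\infty\leq C\ln^4\eps.$$
The lattice $\Gamma'$ and the number $\rho_0$ do not depend on $\eps$, so \eqref{small} holds for small $\eps$. By Lemma \ref{lm5} and \eqref{scale}, $[\rho_0^2\eps^{-2},\infty)\subset\sigma(\A_{V_t})$. Together with \eqref{low} this gives $\sigma(\A_{V_t})=\Sigma$.

Split lattices were treated in Subsection \ref{ss23}, so Theorem \ref{th1} is proved.\qed

\section{\label{sec3}Application to the theory of $3D$ photonic crystals}

In \cite{KK} the scalar result was applied to waves travelling in the periodicity plane of a two-dimensional crystal. Here we treat the full Maxwell system in $\R^3$, for all directions and both polarizations. Gaps for this system with variable permittivity and permeability were constructed by Filonov \cite{Filonov}. We prescribe the whole spectrum.

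Consider an isotropic medium with a smooth periodic permittivity $a>0$ and the permeability $a^{-1}$. Its Maxwell operator is
$$\M_a(E,H)=\big(ia^{-1}\curl H,\ -ia\curl E\big).$$
It is self-adjoint in $L_2(\R^3,a\,dx)^3\oplus L_2(\R^3,a^{-1}dx)^3$ on the fields with $\curl E,\curl H\in L_2$. The conditions $\div(aE)=\div(a^{-1}H)=0$ single out the orthogonal complement of its kernel.

\begin{theorem}\label{th2}
Let $\Gamma\subset\R^3$ be a rectangular lattice, and let $\Sigma$ be a finite-gap set with $\mu_0=0$. There is a real-analytic $\Gamma$-periodic function $a>0$ such that
$$\sigma(\M_a)=\{\omega\in\R:\ \omega^2\in\Sigma\}.$$
The restriction of $\M_a$ to the divergence-free fields has the same spectrum.
\end{theorem}

\begin{proof}
We direct the coordinate axes along the edges of the cell of $\Gamma$. First we find trigonometric polynomials $v_j(x_j)$, $j=1,2,3$, with the periods of $\Gamma$, such that
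\begin{gather}\label{v}
\min\sigma(\A_{v_j})=0,\qquad\sigma(\A_V)=\Sigma\quad\text{for}\quad V=v_1+v_2+v_3.
\end{gather}
For $m=0$ take $v_j=0$. For $m\geq1$, choose $v_2$ and $v_3$ as in the paragraph after Lemma \ref{lm4}, with $\delta=\eps^2w_*/4$. Their first bands then start at $0$ and are shorter than $w_*/2$, and the rest of their spectra lies above $\mu_m$. So $p=v_2+v_3$ satisfies \eqref{P}, and Lemma \ref{lm4} provides $v_1=q$.

Let $\phi_j$ be the positive periodic solution of $-\phi_j''+v_j\phi_j=0$. It is real-analytic. Put $\phi=\phi_1\phi_2\phi_3$ and $a=\phi^2$. The unitary substitution $e=\phi E$, $h=\phi^{-1}H$ transforms $\M_a$ into the operator
$$\begin{pmatrix}0&i\mathcal{C}^*\\-i\mathcal{C}&0\end{pmatrix}\ \text{ in }L_2(\R^3)^6,\qquad\mathcal{C}e=D\times e,\quad D_j=\partial_j-\phi_j'/\phi_j.$$
The operator $\mathcal{C}$ differs from $\curl$ by a bounded operator, so $H^1(\R^3)^3$ is a core for it.

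We now use the standard factorization method (see \cite{Deift}). In $L_2(\R)$ one has $D_j^*D_j=\A_{v_j}$. The solutions of $D_ju=0$ and $D_j^*u=0$ are the multiples of $\phi_j$ and $1/\phi_j$, which are not square integrable. Hence in the polar decomposition
$$D_j=U_jS_j,\qquad S_j=\A_{v_j}^{1/2},$$
the operator $U_j$ is unitary. It maps $\operatorname{dom}D_j=H^1(\R)$ onto $\operatorname{dom}D_j^*=H^1(\R)$.

Let these operators act in the variable $x_j$ in $L_2(\R^3)$. Operators with different indices commute, and each $U_j$ maps $H^1(\R^3)$ onto itself. For $u\in H^1(\R^3)^3$ and $e=(U_1u_1,U_2u_2,U_3u_3)$ we get
$$(D\times e)_1=U_2U_3(S_2u_3-S_3u_2),$$
and similarly for the other two components. Thus, up to unitary factors on the left and on the right, $\mathcal{C}$ is the closure of $u\mapsto S\times u$, where $S=(S_1,S_2,S_3)$.

In a joint spectral representation of the commuting operators $S_j$, the operator $\M_a$ therefore becomes multiplication by the Hermitian matrix
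$$\begin{pmatrix}0&i(s\times)^*\\-i(s\times)&0\end{pmatrix},\qquad s\in\R^3.$$
Its eigenvalues are $0$, $|s|$ and $-|s|$, each of multiplicity two. Multiplication by $|s|^2$ represents $S_1^2+S_2^2+S_3^2=\A_V$, and this operator has trivial kernel. So the part of $\M_a$ orthogonal to its kernel is unitarily equivalent to the direct sum of two copies of $\A_V^{1/2}$ and two copies of $-\A_V^{1/2}$. Since $0\in\Sigma$, both statements follow from \eqref{v}.
\end{proof}

Consequently, any finite collection of bounded open intervals with disjoint closures in $(0,\infty)$ is exactly the set of positive frequency gaps of an isotropic three-dimensional photonic crystal. The crystals in Theorem \ref{th2} are magnetic, and the method does not cover constant permeability.

\end{document}
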